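\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\mathsf p}
\newcommand{\q}{\mathsf q}
\newcommand{\rr}{\mathsf r}
\newcommand{\s}{\mathsf s}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}

\title[Lattice identities of congruence modular varieties]
{Finite $p$-groups decide the lattice identities of congruence modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 08B10; Secondary 06C05, 06B25, 20F14}

\keywords{Congruence modular variety, congruence identity, Gumm terms,
normal subgroup lattice, word problem, lower central series}


\begin{abstract}
The congruence lattices in a congruence modular variety obey many laws
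which do not follow from the modular law. The Arguesian law is the
classical example.

We prove that there is an algorithm which recognizes these laws.
A lattice identity holds in all congruence modular varieties if and only if
it holds in the normal subgroup lattices of finite $p$-groups. The
nilpotency class of the groups to be tested is bounded in terms of the
number of variables.

In particular, the variety generated by the normal subgroup lattices of
all groups is generated by its finite members and has a decidable
equational theory. Both properties are known to fail for the variety of
all modular lattices.
\end{abstract}

\maketitle

By an \emph{algebra} we mean a nonempty set together with some finitary
operations, and by a \emph{variety} the class of all models of a set of
equations. The equivalence relations compatible with the operations of an
algebra are its \emph{congruences}. They form a lattice; for a group, this
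is the lattice of normal subgroups. We say that a lattice identity
\emph{holds} in an algebra if it is true in its congruence lattice, and
that it holds in a variety if it holds in each member. A variety in which
the modular law holds is \emph{congruence modular}. Groups, rings, modules,
quasigroups and lattices provide the familiar examples.

The modular law says much more about a variety than about a single lattice.
Freese and J\'onsson \cite{FJ} discovered that every congruence modular
variety is congruence Arguesian. Cz\'edli, Horv\'ath and Lipparini
\cite{CHL} extended this to the higher Arguesian laws. Such results rest on
the terms of Day \cite{D} and Gumm \cite{G} and on the relation identities
which these terms provide. In \cite{L} Lipparini obtains several of these
identities, with improved bounds, by iterating the Gumm term which
resembles a Maltsev term. The general question behind this line of work is:
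\emph{which lattice identities hold in every congruence modular variety?}

For modular lattices the corresponding question has no effective answer.
Their equational theory is undecidable \cite{F80,He}, and there are
identities true in all finite modular lattices but not in all modular
lattices \cite{F79}. On the positive side, there are decision procedures for
the identities which hold in abelian groups and in many other varieties of
modules \cite{HH,HC}. These procedures are based on linear algebra, and they
do not settle the question, because P\'alfy and Szab\'o \cite{PS} found an
identity which holds in abelian groups and fails in a finite $2$-group. One
can also decide whether a given identity \emph{implies} congruence
modularity \cite{CF}. To the best of our knowledge, no procedure was known
for the identities \emph{implied by} congruence modularity, nor for those
which hold in all groups.

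Here we give such a procedure. We show that an identity which fails in
some congruence modular variety fails already in a finite group of prime
power order. The passage from congruence modular varieties to groups is the
easier part, and it is assembled from known ideas. The substance of the
paper is the passage from arbitrary groups to nilpotent groups. It comes
from an approximation theorem: if a system of congruence conditions in a
free group can be solved modulo a sufficiently deep term of the lower
central series, then it can be solved exactly.

We first collect the classical facts about congruence modularity which we
need. See \cite{FM} for the commutator $[\alpha,\beta]$ of two congruences.
A \emph{polynomial} is a term operation in which some arguments may be
fixed. A \emph{tolerance} is a compatible reflexive symmetric relation,
$\circ$ is composition of relations and $^*$ is transitive closure.

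\begin{theorem}\label{classical}
\cite{G,FM,CH}
Let $\mathcal V$ be a congruence modular variety. The following statements
hold for congruences and tolerances of algebras in $\mathcal V$.
\begin{enumerate}[(1)]
\item There is a ternary term $t$, the first nontrivial term in a sequence
of Gumm terms, such that $t(x,y,y)=x$ holds in $\mathcal V$ and
$a\mathrel\beta b$ implies $t(a,a,b)\mathrel{[\beta,\beta]}b$.
\item The commutator is symmetric, distributes over joins and lies below
the meet. If $[\beta,\delta]\le\kappa$, $a\mathrel\beta b$,
$e\mathrel\delta e'$ and $f$ is a binary polynomial, then
$f(e,a)\mathrel\kappa f(e,b)$ implies $f(e',a)\mathrel\kappa f(e',b)$.
\item $\Theta^*\cap\Psi^*=(\Theta\cap\Psi)^*$, for all tolerances $\Theta$
and $\Psi$.
\end{enumerate}
\end{theorem}

For (3) see also \cite[Corollary 6(4)]{L} and the comments following it.
Our main result is the next theorem. We prove it after some auxiliary
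results, and then derive the algorithm in Theorem \ref{dec}.

\begin{theorem}\label{main}
For every $k$ there is a number $c(k)$ such that the following conditions
are equivalent, for every lattice identity $\varepsilon$ in $k$ variables.
\begin{enumerate}[(1)]
\item $\varepsilon$ holds in every congruence modular variety.
\item $\varepsilon$ holds in every group.
\item $\varepsilon$ holds in every finite group of prime power order and
nilpotency class at most $c(k)$.
\end{enumerate}
\end{theorem}

Our notation for groups is the following. The free group on $X$ is $F(X)$.
Juxtaposition of subgroups denotes their product. Commutators of subgroups
are left-normed, and $[H,{}_nG]$ is $[H,G,\dots,G]$ with $n$ copies of $G$.
The lower central series of $M$ is $\gamma_c(M)=[M,{}_{c-1}M]$, for
$c\ge1$. We write $[m]=\{1,\dots,m\}$.

The phrase ``for $d$ large'' always means: for every $d$ above a bound which
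depends \emph{only on the integer parameters} of the statement. The bound
does not depend on the sets, graphs or groups involved.

\begin{definition}\label{system}
Let $\sigma_1,\dots,\sigma_k$ be equivalence relations on a set $X$. Put
$F=F(X)$, and let $N_i$ be the kernel of the natural map
$F\to F(X/\sigma_i)$. A \emph{system with $k$ labels} consists of these data
and of a graph whose edges carry labels from $[k]$. Multiple edges are
allowed. At some vertices, called \emph{anchored}, a letter from $X$ is
prescribed.

An \emph{assignment} $w$ gives an element $w_v\in F$ to each vertex $v$, and
gives the prescribed letter to each anchored vertex. If $S$ is a normal
subgroup of $F$, then $w$ is a \emph{solution modulo $S$} if
\[
w_u\equiv w_v \pmod{N_iS},\quad\text{for every edge $uv$ with label $i$.}
\]
A \emph{solution} is a solution modulo the trivial subgroup. Two assignments
are \emph{congruent modulo $S$} if they are so at each vertex.
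\end{definition}

We now state the approximation theorem. Only the case $m=1$, $M_1=F$ is
needed for Theorem \ref{main}, but the induction requires the general case.

\begin{theorem}\label{approx}
Let $k\ge0$ and $m,c\ge1$. For $d$ large, the following holds for every
system with $k$ labels and all normal subgroups $M_1,\dots,M_m$ of $F$.

If $w$ is a solution modulo $\gamma_d(M_j)$ for each $j$, then there is a
solution which is congruent to $w$ modulo $\gamma_c(M_j)$ for each $j$.
\end{theorem}

The proof uses two lemmas about free groups, which we state here and prove
in the appendix. Recall that normal subgroups satisfy
\begin{equation}\label{comm}\tag{C}
[AB,C]=[A,C][B,C],\qquad [A,[B,C]]\le[A,B,C][A,C,B].
\end{equation}
By the second formula, an iterated commutator of normal subgroups, bracketed
in any way, lies in the product of the left-normed commutators having the
same entries in some order.

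For normal subgroups $M_1,\dots,M_m$, let $K_c(M_1,\dots,M_m)$ be the
product of all the subgroups $[M_{j_1},\dots,M_{j_n}]$ in which every index
from $[m]$ occurs at least $c$ times. Then $K_c(M)=\gamma_c(M)$ and
$K_c(M_1,\dots,M_m)\le\bigcap_j\gamma_c(M_j)$. In a free group there is a
converse of Artin--Rees type.

\begin{lemma}\label{AR}
Let $m,c\ge1$. For $d$ large, any normal subgroups $M_1,\dots,M_m$ of a free
group satisfy
\[
\gamma_d(M_1)\cap\dots\cap\gamma_d(M_m)\le K_c(M_1,\dots,M_m).
\]
\end{lemma}

Let $N$ be a further normal subgroup, and expand $K_{2c}(M_1N,\dots,M_mN)$
by \eqref{comm}. Each resulting commutator has either at least $c$ entries
$N$, or at least $c$ entries $M_j$ for every $j$. So Lemma \ref{AR} gives,
for $d$ large, the following Chinese remainder property of free groups.
\begin{equation}\label{CR}\tag{CR}
\bigcap_{j}\gamma_d(M_jN)\le\Bigl(\bigcap_j\gamma_c(M_j)\Bigr)\gamma_c(N).
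\end{equation}

For the second lemma, let $\Phi$ be a free group with normal subgroups
$\Phi_1,\dots,\Phi_m$. For a set $Y$, let $R_Y$ be the kernel of the
retraction $F(Y)*\Phi\to\Phi$ which kills $Y$, and put
\[
B_j^Y(c)=R_Y\cap\gamma_c(R_Y\Phi_j).
\]
A map $Y\to Y'\cup\{1\}$, together with the identity of $\Phi$, induces a
homomorphism $R_Y\to R_{Y'}$. We call it a \emph{substitution}.

\begin{lemma}\label{trunc}
Let $m,c\ge1$. For $d$ large, and for all $\Phi,\Phi_1,\dots,\Phi_m$ as
above, there are maps $s_Y\colon R_Y\to R_Y$, one for each set $Y$, with the
following properties.
\begin{enumerate}[(1)]
\item They commute with substitutions, and $s_Y$ fixes $Y\cup\{1\}$
pointwise.
\item $s_Y(u)\equiv u$ modulo $B_j^Y(c)$, for all $u$ and $j$.
\item If $u\equiv v$ modulo $B_j^Y(d)$ for each $j$, then
$s_Y(u)\equiv s_Y(v)$ modulo $\gamma_c(R_Y)$.
\end{enumerate}
\end{lemma}

The maps $s_Y$ need not be homomorphisms. They play the role of the
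truncation of a Taylor series, and they allow us to make an approximate
solution accurate along one more subgroup.

\begin{lemma}\label{local}
Let $m,c\ge1$. For $d$ large, the following holds for every system and all
normal subgroups $M_1,\dots,M_m$ of $F$. Put $N=N_1\cdots N_k$.

If $w$ is a solution modulo $\gamma_d(M_j)$ for each $j$, then there is a
solution modulo $\gamma_c(N)$ which is congruent to $w$ modulo
$\gamma_c(M_j)$ for each $j$.
\end{lemma}

\begin{proof}
Choose $e\ge c$ such that \eqref{CR} holds with $e$ in place of $d$. Then
take $d\ge\max(e,2)$ as in Lemma \ref{trunc}, applied with $e$ in place
of $c$.

Let $X_0$ be a set of representatives for the join of
$\sigma_1,\dots,\sigma_k$, and let $\bar x\in X_0$ represent $x$. Put
$\Phi=F(X_0)$ and $Y=\{x\bar x^{-1}\mid x\in X\setminus X_0\}$. Then
$F=F(Y)*\Phi$ and $N=R_Y$. Moreover $M_jN=R_Y\Phi_j$, where
$\Phi_j=\Phi\cap M_jN$. The same construction on $X/\sigma_i$, with the same
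representatives, gives $F/N_i=F(Y_i)*\Phi$. The projection $F\to F/N_i$ is
the identity on $\Phi$ and restricts to a substitution $R_Y\to R_{Y_i}$.

Write $w_v=n_vg_v$, with $n_v\in N$ and $g_v\in\Phi$. On a connected
component of the graph, all the $g_v$ are congruent modulo
$\gamma_d(\Phi_j)$, for each $j$. If $v$ is anchored, then
$n_v\in Y\cup\{1\}$ and $g_v\in X_0$. Distinct letters are not congruent
modulo $\gamma_2(\Phi)$, so anchored vertices in the same component have the
same $g_v$. In each component choose a vertex $v_0$, anchored if possible,
and put $h_v=g_{v_0}$ throughout the component. Define
\[
w'_v=s_Y(n_v)\,h_v .
\]
By Lemma \ref{trunc}(1), $w'$ is an assignment. By Lemma \ref{trunc}(2), it
is congruent to $w$ modulo $\gamma_e(M_jN)$, for each $j$.

Consider an edge $uv$ with label $i$. We have $h_u=h_v$ and
$n_uh_u\equiv n_vh_v$ modulo $N_i\gamma_d(M_jN)$. Hence the images of $n_u$
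and $n_v$ in $R_{Y_i}$ are congruent modulo $B_j^{Y_i}(d)$, for each $j$. By
Lemma \ref{trunc}(1) and (3), $s_Y(n_u)\equiv s_Y(n_v)$ modulo
$N_i\gamma_e(N)$. Thus $w'$ is a solution modulo $\gamma_e(N)$.

By \eqref{CR} we can write $w_v^{-1}w'_v=a_vb_v$, with
$a_v\in\bigcap_j\gamma_c(M_j)$ and $b_v\in\gamma_c(N)$. At anchored vertices
take $a_v=b_v=1$. The assignment $v\mapsto w_va_v$ is congruent to $w$ modulo
each $\gamma_c(M_j)$ and to $w'$ modulo $\gamma_c(N)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
We use induction on $k$, for all $m$ and $c$ at once. If $k=0$, there are no
edges and $w$ is a solution.

Let $k\ge1$. Put $L_i=N_iN_{i+1}\cdots N_k$ for $i\le k$, and $L_{k+1}=1$.
Call an assignment \emph{$(i,e)$-good} if it is a solution modulo each of the
$m+1$ subgroups
\[
\gamma_e(M_1),\ \dots,\ \gamma_e(M_m),\ \gamma_e(L_i).
\]
Choose $c=e_{k+1}\le e_k\le\dots\le e_1\le d$ in such a way that $e_i$ is
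large for the theorem with parameters $k-1$, $m+1$, $e_{i+1}$, and $d$ is
large for Lemma \ref{local} with parameters $m$, $e_1$. That lemma gives a
$(1,e_1)$-good assignment $w^1$ congruent to $w$ modulo each
$\gamma_{e_1}(M_j)$.

Suppose that $i\le k$ and $w^i$ is $(i,e_i)$-good. Delete the edges with
label $i$, and apply the inductive hypothesis to the remaining system and to
the subgroups $M_1,\dots,M_m,L_i$. Writing $e=e_{i+1}$, we obtain an
assignment $w^{i+1}$ which is congruent to $w^i$ modulo each
$\gamma_e(M_j)$ and modulo $\gamma_e(L_i)$, and which satisfies exactly all
the conditions with label other than $i$. The conditions with label $i$
still hold modulo each $N_i\gamma_e(M_j)$ and modulo $N_i\gamma_e(L_i)$. But
$L_i=N_iL_{i+1}$, so
\[
N_i\gamma_e(L_i)=N_i\gamma_e(L_{i+1}).
\]
Therefore $w^{i+1}$ is $(i+1,e_{i+1})$-good.

Since $L_{k+1}=1$, the assignment $w^{k+1}$ is a solution. All the
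assignments we have constructed are congruent to $w$ modulo each
$\gamma_c(M_j)$.
\end{proof}

The closest precedent of Theorem \ref{approx} which we know in the literature
is Curtis's convergence theorem \cite{Cu}. By that theorem, each homotopy
group of a connected free simplicial group can be computed in a nilpotent
quotient. There the relevant normal subgroups are the kernels of the face
maps. In Theorem \ref{approx} both the equivalence relations and the graph
are arbitrary, and there is no connectivity assumption.

We now connect systems with lattice identities, by the method of Pixley
\cite{P} and Wille \cite{W}. An identity amounts to two inclusions, so we may
assume that $\varepsilon$ has the form $\p\le\q$, for lattice terms $\p$ and
$\q$ in $k$ variables.

To a lattice term $\rr$ we attach a connected labelled graph $G(\rr)$ with
an initial and a final vertex. The graph of the $i$-th variable is one edge
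with label $i$. For a meet, connect the two graphs in parallel, and for a
join, connect them in series. Let $\rr^\circ$ be obtained from $\rr$ by
reading meet as intersection and join as composition. If
$\bar\alpha=(\alpha_1,\dots,\alpha_k)$ are equivalence relations on $A$, then
$(a,b)\in\rr^\circ(\bar\alpha)$ if and only if the vertices of $G(\rr)$ can be
mapped to $A$ so that the initial and final vertices go to $a$ and $b$, and
the ends of each edge with label $i$ go to $\alpha_i$-related elements. We
call such a map a \emph{witness}.

Let $X$ be the vertex set of $G(\p)$, with initial vertex $x$ and final
vertex $y$. Let $\sigma_i$ be the equivalence relation generated by the edges
with label $i$. The system $\Sigma(\varepsilon)$ consists of these data and of
the graph $G(\q)$, whose initial and final vertices are anchored at $x$
and $y$.

\begin{lemma}\label{PW}
If $S$ is normal in $F$ and $\varepsilon$ holds in $F/S$, then
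$\Sigma(\varepsilon)$ has a solution modulo $S$. Moreover, $\varepsilon$ holds
in every group if and only if $\Sigma(\varepsilon)$ has a solution.
\end{lemma}

\begin{proof}
Congruences of a group permute, so $\rr$ and $\rr^\circ$ agree on them. Let
$\alpha_i$ be the congruence of $F/S$ given by $N_iS/S$. The natural map
$X\to F/S$ witnesses $(xS,yS)\in\p^\circ(\bar\alpha)$. A witness for
$(xS,yS)\in\q^\circ(\bar\alpha)$ lifts to a solution modulo $S$. This proves
the first statement and, with $S=1$, half of the second.

Conversely, a witness for $(a,b)\in\p^\circ(\bar\alpha)$ in a group $H$
extends to a homomorphism $F\to H$ which maps $N_i$ into the normal subgroup
associated with $\alpha_i$. It maps any solution of $\Sigma(\varepsilon)$ to a
witness for $(a,b)\in\q^\circ(\bar\alpha)$.
\end{proof}

To use a solution in a congruence modular variety, we have to evaluate group
words by means of the term $t$ of Theorem \ref{classical}. The first step in
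the next proof adapts the local-to-global argument for Maltsev terms, see
\cite{Ho}, to nested occurrences of $t$; compare also the iteration in
\cite[Theorem 5]{L}. For a genuine Maltsev operation, the second step goes
back to Sipacheva \cite{S}; see also the Catalan terms of \cite{BGJLW}.

\begin{lemma}\label{catalan}
Let $t$ be a ternary operation on a set $E$ such that $t(x,y,y)=x$. Let
$\Lambda$ be the monoid generated by the maps $z\mapsto t(e,e,z)$, for
$e\in E$. For every finite $C\subseteq E$ and every odd $n$, there are
polynomials $f_1,f_3,\dots,f_n$ of $(E,t)$ such that $f_1\in\Lambda$ and
\begin{equation}\label{canc}\tag{*}
f_l(a_1,\dots,a_l)=f_{l-2}(a_1,\dots,a_{i-1},a_{i+2},\dots,a_l)
\end{equation}
whenever $l$ is odd, $3\le l\le n$, $a_1,\dots,a_l\in C$ and $a_i=a_{i+1}$.
\end{lemma}

\begin{proof}
We first claim that, for every finite $C'\subseteq E$, there are a ternary
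polynomial $\mu$ and some $\lambda\in\Lambda$ such that
\begin{equation}\label{QM}\tag{M}
\mu(a,b,b)=\lambda(a),\qquad \mu(a,a,b)=\lambda(b),\qquad
\text{for }a,b\in C'.
\end{equation}
Start with the first projection and the identity map. We keep the first
equation valid on all of $E$, and secure the second for one pair $(a,b)$ at
a time. Given a new pair, put $e=\mu(a,a,b)$ and
\[
\lambda'(x)=t(e,e,\lambda(x)),\qquad
\mu'(x,y,z)=t\bigl(t(e,e,\mu(x,y,z)),\ \mu(y,y,z),\ \lambda(z)\bigr).
\]
Whenever $\mu(y,y,z)=\lambda(z)$, we have
$\mu'(x,y,z)=t(e,e,\mu(x,y,z))$. Hence $\mu'$ and $\lambda'$ satisfy the
first equation, and also the second for all the earlier pairs. For the new
pair, $\mu'(a,a,b)=t(e,e,\lambda(b))=\lambda'(b)$. The claim follows.

We now use induction on $n$, starting with the identity map as $f_1$.
Suppose that $f_1,\dots,f_{n-2}$ are given. For $1\le i<n$, let
$u_i(\bar x)$ be $f_{n-2}$ applied to $\bar x=(x_1,\dots,x_n)$ with $x_i$ and
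$x_{i+1}$ deleted, and let $C_i=\{\bar a\in C^n\mid a_i=a_{i+1}\}$. Then
$u_i$ and $u_j$ agree on $C_i\cap C_j$. Indeed, if $|i-j|=1$ the two shortened
tuples coincide, and if $|i-j|\ge2$ we apply \eqref{canc}.

Suppose that $2\le i<n$ and that a polynomial $g$ agrees with $u_j$ on $C_j$,
for every $j<i$. For $i=2$ we can take $g=u_1$. Let $\bar x'$ be $\bar x$ with
$x_{i+1}$ replaced by $x_i$. Choose $\mu$ and $\lambda$ as in \eqref{QM}, for
the set of values of $g$ and $u_i$ on $C^n$, and put
\[
g'(\bar x)=\mu\bigl(g(\bar x),g(\bar x'),u_i(\bar x)\bigr).
\]
If $\bar a\in C_i$, then $\bar a'=\bar a$, so $g'(\bar a)=\lambda u_i(\bar a)$.
If $\bar a\in C_j$ and $j<i$, then $\bar a'\in C_i\cap C_j$, so
$g(\bar a')=u_i(\bar a')=u_i(\bar a)$ and $g'(\bar a)=\lambda u_j(\bar a)$.
Replace $g$ by $g'$ and each $f_l$ by $\lambda f_l$. This preserves
\eqref{canc} and the condition $f_1\in\Lambda$, and gives our assumption for
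$i+1$. After the step $i=n-1$, take $f_n=g$.
\end{proof}

\begin{proposition}\label{transfer}
If $\p\le\q$ holds in every group, then it holds in every algebra
$\mathbf A$ of a congruence modular variety.
\end{proposition}

\begin{proof}
We use induction on the number $k$ of variables. Let
$\alpha_1,\dots,\alpha_k$ be congruences of $\mathbf A$, and put
\[
\beta=\p(\bar\alpha),\qquad\kappa=\q(\bar\alpha),\qquad
\delta=\alpha_1\vee\dots\vee\alpha_k .
\]

We first show that $[\beta,\delta]\le\kappa$. For a term $\rr$, let $\rr_i$ be
obtained by substituting the top element $1$ for the $i$-th variable. It
simplifies either to $1$ or to a term in fewer variables. The inclusion
$\p_i\le\q_i$ holds in every group. If $\q_i$ does not simplify to $1$, then
neither does $\p_i$, as we see by evaluating at the trivial subgroup of a
nontrivial group; in that case the inductive hypothesis applies. So in every
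case $\beta\le\p_i(\bar\alpha)\le\q_i(\bar\alpha)$. By Theorem
\ref{classical}(2) and induction on $\rr$, we have
$[\rr_i(\bar\alpha),\alpha_i]\le\rr(\bar\alpha)$ for every term $\rr$. Hence
$[\beta,\alpha_i]\le\kappa$ for all $i$, and $[\beta,\delta]\le\kappa$.

Next, as in \cite{CHL}, it is enough to prove
$\p^\circ(\bar\alpha)\subseteq\kappa$. To see this, attach a tolerance
$\Theta_\rr$ to each term: take $\alpha_i$ for the $i$-th variable, and put
\[
\Theta_{\rr\wedge\s}=\Theta_\rr\cap\Theta_\s,\qquad
\Theta_{\rr\vee\s}=(\Theta_\rr\circ\Theta_\s)\cap(\Theta_\s\circ\Theta_\rr).
\]
Then $\Theta_\rr\subseteq\rr^\circ(\bar\alpha)$, while
$\Theta_\rr^*=\rr(\bar\alpha)$ by Theorem \ref{classical}(3).

So let $h\colon X\to A$ witness $(a,b)\in\p^\circ(\bar\alpha)$. The set
$C=h(X)$ lies in the $\delta$-class $E$ of $a$, and $E$ is closed under the
idempotent term $t$ of Theorem \ref{classical}(1).

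By Lemma \ref{PW}, $\Sigma(\varepsilon)$ has a solution $w$. Let $\varphi$ be
the endomorphism of $F$ sending each letter $z$ to $zx^{-1}$. The map
$u\mapsto\varphi(u)x$ fixes the letters and preserves congruence modulo each
$N_i$. Applying it, we may assume that each $w_v$ is written as an alternating
word $z_1z_2^{-1}z_3\cdots z_l$ of odd length, and as one letter if $v$ is
anchored. Take polynomials as in Lemma \ref{catalan}, with $n$ the greatest
of these lengths, and put
\[
a_v=f_l(h(z_1),\dots,h(z_l)).
\]

Let $uv$ be an edge with label $i$. In the words $w_u$ and $w_v$ replace each
letter by a fixed representative of its $\sigma_i$-class. This does not
change $a_u$ and $a_v$ modulo $\alpha_i$. The two new words are equal in $F$,
so they reduce to the same word by deleting pairs of adjacent equal letters.
By \eqref{canc}, $a_u\mathrel{\alpha_i}a_v$. Thus the elements $a_v$ witness
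\[
(f_1(a),f_1(b))\in\q^\circ(\bar\alpha)\subseteq\kappa .
\]

It remains to remove $f_1$. Suppose that $a',b',e\in E$, that
$a'\mathrel\beta b'$ and that $t(e,e,a')\mathrel\kappa t(e,e,b')$. By Theorem
\ref{classical}(2) we may replace $e$ by $a'$, so
$a'\mathrel\kappa t(a',a',b')$. Since
$[\beta,\beta]\le[\beta,\delta]\le\kappa$, Theorem \ref{classical}(1) gives
$a'\mathrel\kappa b'$. Now $f_1$ is a composite of maps $z\mapsto t(e,e,z)$,
and these preserve $\beta$ and $E$. Removing them one at a time, we get
$a\mathrel\kappa b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (3), and (2) implies (1) by Proposition \ref{transfer}.
Let $d\ge2$ be large for Theorem \ref{approx} with $k$ labels and $m=c=1$,
and put $c(k)=d-1$. We prove that (3) implies (2).

Consider $\Sigma(\varepsilon)$ and the finitely generated nilpotent group
$H=F/\gamma_d(F)$. A finite quotient of $H$ is the direct product of its Sylow
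subgroups, and its normal subgroup lattice is the product of theirs. So, by
(3), $\varepsilon$ holds in every finite quotient of $H$. We show that it
holds in $H$.

Below, $U$ and $U'$ denote normal subgroups of finite index in $H$. We use
Maltsev's theorem that every subgroup of a finitely generated nilpotent group
is closed in the profinite topology; see \cite{Se}. Given normal subgroups
$A$ and $B$ of $H$ and given $U$, there is $U'$ with
\[
AU'\cap BU'\le(A\cap B)U .
\]
Indeed, let $\Delta$ and $\Delta_U$ be the diagonal images of $H$ and $U$ in
$H/A\times H/B$. The set $\Delta\setminus\Delta_U$ is a finite union of cosets
of $\Delta_U$, so it is closed, and it does not contain the identity. Choose
$U'$ so that the image of $U'\times U'$ misses it.

By induction on a term $\rr$, it follows that for all normal subgroups
$H_1,\dots,H_k$ and every $U$ there is $U'$ with
$\rr(H_1U',\dots,H_kU')\le\rr(H_1,\dots,H_k)U$. Taking $\rr=\q$ and using
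$\varepsilon$ in $H/U'$, we get
$\p(H_1,\dots,H_k)\le\q(H_1,\dots,H_k)U$. Since $U$ is arbitrary and
$\q(H_1,\dots,H_k)$ is closed, $\varepsilon$ holds in $H$.

By Lemma \ref{PW}, $\Sigma(\varepsilon)$ has a solution modulo $\gamma_d(F)$.
By Theorem \ref{approx}, with $M_1=F$, it has a solution. By Lemma \ref{PW}
again, $\varepsilon$ holds in every group.
\end{proof}

\begin{theorem}\label{dec}
There is an algorithm which decides whether a lattice identity holds in every
congruence modular variety.

The variety generated by the normal subgroup lattices of all groups is
generated by its finite members. Its finitely generated free lattices are
residually finite and have a solvable word problem.
\end{theorem}

\begin{proof}
Given an inclusion $\varepsilon$, run two searches in parallel. The first
looks for a solution of $\Sigma(\varepsilon)$; each candidate is checked by
reducing words in the free groups $F(X/\sigma_i)$. The second looks for a
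finite group in which $\varepsilon$ fails. By Lemma \ref{PW} and Theorem
\ref{main}, exactly one search succeeds, and this decides the equivalent
conditions of Theorem \ref{main}. The other statements follow from this and
from the equivalence of (2) and (3) in that theorem.
\end{proof}

\begin{remark}
These results cannot be strengthened in three natural ways. By \cite{PS}, one
cannot take $c(k)=1$ for all $k$. The algorithm cannot be replaced by a finite
set of axioms, since the identities of normal subgroup lattices are not
finitely based \cite{F94}; see also \cite{FL}. Finally, decidability does not
extend from identities to implications between lattice equations, by
\cite{Hu,Li}.

The algorithm does not use the value of $c(k)$, and we have not tried to
estimate it. We leave open the growth of the least possible $c(k)$, including
whether it is unbounded, as well as the computational complexity of the
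decision problem.
\end{remark}

\section*{Appendix}

Here we prove Lemmas \ref{AR} and \ref{trunc}.

The proof of Lemma \ref{AR} uses some simplicial homotopy theory. This is
natural: for suitable subgroups of a free group, the quotient of
$\bigcap_jM_j$ by $K_1(M_1,\dots,M_m)$ is a homotopy group of the $2$-sphere
\cite{Wu}. The argument follows the pattern of the higher Hopf formulas of
Brown and Ellis \cite{BE}, applied to towers.

A \emph{tower} is a sequence $\dots\to T(2)\to T(1)$. A tower of groups is
\emph{pro-trivial} if for every $c$ some map $T(d)\to T(c)$ is trivial. If the
outer terms of a three-term exact sequence of towers are pro-trivial, so is
the middle term. A map of towers of abelian groups is a
\emph{pro-isomorphism} if its kernel and cokernel are pro-trivial. We write
$\mathrm BG$ for the classifying space of a simplicial group $G$. Homology has
integer coefficients. Besides the long exact homotopy sequence, we use the
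following known facts.

\begin{enumerate}
\item[(H1)] If a simplicial group $G$ is free in each degree, then
$\pi_n(G_{\ab})\cong H_{n+1}(\mathrm BG)$ for $n\ge0$, naturally in $G$. This
follows from the standard spectral sequence
$\pi_iH_j(G_\bullet)\Rightarrow H_{i+j}(\mathrm BG)$.
\item[(H2)] Let $G(c)$ be a tower of simplicial groups such that $\pi_nG(c)$
is pro-trivial for each $n\ge1$. Then
$H_n(\mathrm BG(c))\to H_n(\pi_0G(c))$ is a pro-isomorphism for each $n$. See
\cite[Chapter III, \S3]{BK}.
\item[(H3)] If $M$ is a free group, of any rank, then
$H_n(M)\to H_n(M/\gamma_c(M))$ is a pro-isomorphism for each $n$, the source
being a constant tower. Indeed, the tower $K(M/\gamma_c(M),1)$ is weakly
pro-homotopy equivalent to the integral completion tower of $K(M,1)$
\cite[Chapter IV, \S\S4--5]{BK}, and the map from a space to its completion
tower is a pro-isomorphism in homology \cite{Dr},
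\cite[Chapter III, \S6]{BK}.
\end{enumerate}

Let $M$ be a normal subgroup of a free group $F$. Then $M$ is free, and (H3),
with a comparison of the Hochschild--Serre spectral sequences over $F/M$,
shows that
\begin{equation}\label{H4}\tag{H4}
H_n(F)\to H_n(F/\gamma_c(M))\ \text{ is a pro-isomorphism for each $n$.}
\end{equation}

\begin{proof}[Proof of Lemma \ref{AR}]
It is enough to find $d$ separately for each free group $F$ and each choice of
$M_1,\dots,M_m$. For suppose that, for fixed $m$ and $c$, every $d$ has a
counterexample. Form the free product of these counterexamples, and let $M_j$
be the normal closure of their $j$-th subgroups. Retracting onto the factors,
we see that no $d$ works for this one group.

For decreasing sequences of subgroups, write $S\lesssim T$ if for every $c$
there is $d$ with $S(d)\le T(c)$. We usually omit the index $c$. We use
induction on $m$, the case $m=1$ being trivial. Let $m\ge2$. Subgroups of free
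groups are free, so we may assume $F=M_1\cdots M_m$. For $I,J\subseteq[m]$ put
\[
A_j=\gamma_c(M_j),\qquad A^I=\bigcap_{i\in I}A_i,\qquad
A_J=\prod_{j\in J}A_j,
\]
with $A^\emptyset=F$ and $A_\emptyset=1$. Put $Z=A^{[m]}$ and
$K=K_c(M_1,\dots,M_m)$. We have to prove $Z\lesssim K$. We write $Ij$ for
$I\cup\{j\}$, and $I$ and $J$ will always be disjoint.

\smallskip
\emph{Step 1: approximate distributivity.} We have
\begin{equation}\label{dist}\tag{D}
A^I\cap A_J\lesssim\prod_{j\in J}A^{Ij}.
\end{equation}
This is trivial if $|J|\le1$. Otherwise put $M_J=\prod_{j\in J}M_j$, and note
that $A_J\le\gamma_c(M_J)$. Apply the inductive hypothesis to the $|I|+1<m$
subgroups $M_i$ $(i\in I)$ and $M_J$, with $|J|c$ in place of $c$. Expand the
entries $M_J$ by \eqref{comm}. In each resulting commutator every $i\in I$
and some $j\in J$ occur at least $c$ times. This proves \eqref{dist}.

\smallskip
\emph{Step 2: a resolution.} Consider the category of groups with $m$
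distinguished normal subgroups. The functor which takes such an object to the
family of the $2^m$ intersections of its subgroups, regarded as sets, has a
left adjoint. The adjoint takes a family $(S_T)_{T\subseteq[m]}$ to the free
group on the disjoint union of the $S_T$. We say that the generators from
$S_T$ have \emph{type} $T$. The $j$-th distinguished subgroup is the normal
closure of the generators whose type contains $j$.

Let $(P;\tilde A_1,\dots,\tilde A_m)$ be the standard simplicial resolution
of $(F;A_1,\dots,A_m)$ given by this adjunction; see \cite[\S8.6]{We}. It is
functorial, so it is a tower in $c$. Define $\tilde A^I$, $\tilde A_J$ and
$\tilde Z$ as above. After applying the right adjoint, the standard resolution
has an extra degeneracy. Hence, for every $I$,
\[
\pi_0\tilde A^I=A^I,\qquad \pi_n\tilde A^I=1\quad(n\ge1).
\]

In a fixed simplicial degree, let $r_j$ be the endomorphism which kills the
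generators whose type contains $j$ and fixes the others. The $r_j$ are
commuting idempotents, and $\tilde A_J$ is the kernel of the composite of the
$r_j$ with $j\in J$. In particular, $P/\tilde A_J$ is free in each degree. If
$u\in\tilde A^I\cap\tilde A_J$ and $j\in J$, then
$u\,r_j(u)^{-1}\in\tilde A^{Ij}$ and
$r_j(u)\in\tilde A^I\cap\tilde A_{J\setminus\{j\}}$. Thus
\[
\tilde A^I\cap\tilde A_J=\prod_{j\in J}\tilde A^{Ij}.
\]

Let $Q(I,J)$ be the image of $\tilde A^I$ in $P/\tilde A_J$. By the last
formula, $\pi_0Q(I,J)=A^I/\prod_{j\in J}A^{Ij}$, and for $l\notin I\cup J$
there is an exact sequence of simplicial groups
\[
1\to Q(Il,J)\to Q(I,J)\to Q(I,Jl)\to1 .
\]
The kernel of $\pi_0Q(Il,J)\to\pi_0Q(I,J)$ is contained in
$(A^{Il}\cap A_J)/\prod_{j\in J}A^{Ilj}$, so it is pro-trivial by
\eqref{dist}. The long exact sequence and induction on $|J|$ now show that
$\pi_nQ(I,J)$ is pro-trivial, for all $I$, $J$ and $n\ge1$.

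\smallskip
\emph{Step 3: abelianization.} Apply (H2) to $Q(\emptyset,J)=P/\tilde A_J$,
whose $\pi_0$ is $F/A_J$. By \eqref{comm} we have
$\gamma_{|J|c}(M_J)\le A_J\le\gamma_c(M_J)$ for $J\ne\emptyset$, so \eqref{H4}
holds also for the tower $F/A_J$. Since $H_n(\mathrm BP)=H_n(F)$, the map
$H_n(\mathrm BP)\to H_n(\mathrm B(P/\tilde A_J))$ is a pro-isomorphism. By
(H1), the map $P_{\ab}\to(P/\tilde A_J)_{\ab}$ induces pro-isomorphisms on all
homotopy groups, for every $J$.

Let $E(I,J)$ be the image of $\tilde A^I$ in $(P/\tilde A_J)_{\ab}$. In each
degree it is free abelian on the generators whose type contains $I$ and is
disjoint from $J$. So for $l\notin I\cup J$ the sequence
\[
0\to E(Il,J)\to E(I,J)\to E(I,Jl)\to0
\]
is exact. For $I=\emptyset$, the map $E(I,J)\to E(I,Jl)$ induces
pro-isomorphisms on homotopy groups, by the preceding paragraph. Hence all
homotopy groups of $E(\{l\},J)$ are pro-trivial. By induction on $|I|$, the
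same holds for $E(I,J)$ whenever $I\ne\emptyset$. In particular,
\[
\pi_0E([m],\emptyset)=\pi_0\bigl(\tilde Z/(\tilde Z\cap[P,P])\bigr)
\quad\text{is pro-trivial.}
\]

For $0\le l\le m$, let $\tilde C_l$ be the product of the subgroups
$[\tilde A^I,\tilde A^J]$ over all disjoint $I$, $J$ with $I\cup J=[l]$. Thus
$\tilde C_0=[P,P]$. Work in a fixed degree. Suppose that $I\cup J=[l-1]$,
$a\in\tilde A^I$ and $b\in\tilde A^J$. Then $a\equiv r_l(a)$ modulo
$\tilde A^{Il}$ and $b\equiv r_l(b)$ modulo $\tilde A^{Jl}$, so
$[a,b]\equiv r_l([a,b])$ modulo $\tilde C_l$. Therefore $u\equiv r_l(u)$
modulo $\tilde C_l$ for every $u\in\tilde C_{l-1}$, and so
$\tilde C_{l-1}\cap\tilde A_l\le\tilde C_l$. It follows that
$\tilde Z\cap[P,P]\le\tilde C_m$.

Consequently the augmentation maps the pro-trivial tower
$\pi_0E([m],\emptyset)$ onto the tower
$Z/\prod_{I\cup J=[m]}[A^I,A^J]$. This means that
\[
Z\lesssim\prod_{I\cup J=[m]}[A^I,A^J].
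\]

\smallskip
\emph{Step 4: conclusion.} If $I$ and $J$ are both nonempty, the inductive
hypothesis applies to $A^I$ and to $A^J$, and \eqref{comm} gives
$[A^I,A^J]\lesssim K$. The remaining factor is $[Z,F]$. Hence
$Z\lesssim K[Z,F]$. By iteration, $Z\lesssim K[Z,{}_nF]$ for each fixed $n$.

Now fix $c$. By the inductive hypothesis there is $e\ge c$ such that
$Z(e)\le K_c(M_i:i\ne j)$ for every $j$. With $n=mc$, choose $d$ such that
$Z(d)\le K(e)[Z(e),{}_nF]$. Since $F=M_1\cdots M_m$, the group
$[Z(e),{}_nF]$ is the product of the groups $[Z(e),M_{j_1},\dots,M_{j_n}]$. In
each of them some index $j$ occurs at least $c$ times, so each lies in $K(c)$,
by the choice of $e$. Thus $Z(d)\le K(c)$.
\end{proof}

For Lemma \ref{trunc} we need two elementary facts. First, in a semidirect
product $G=H\rtimes\Psi$ we have
\begin{equation}\label{N1}\tag{N1}
H\cap\gamma_c(G)=[H,{}_{c-1}G].
\end{equation}
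Indeed, $\gamma_c(G)=[H,{}_{c-1}G]\gamma_c(\Psi)$ by induction, because
$[H,\gamma_c(G)]\le[H,{}_cG]$. Second, if $H$ is normal in $G$, then
\begin{equation}\label{N2}\tag{N2}
[H,{}_eG]\le[H,H]\quad\text{implies}\quad[H,{}_{ec^2}G]\le\gamma_c(H).
\end{equation}
Indeed, the $G$-module $\gamma_i(H)/\gamma_{i+1}(H)$ is a quotient of the
$i$-th tensor power of $H_{\ab}$, so it is annihilated by the $ie$-th power of
the augmentation ideal.

\begin{proof}[Proof of Lemma \ref{trunc}]
We begin with a single letter $\xi$. The group $R=R_{\{\xi\}}$ is free on the
elements $\xi_g=g\xi g^{-1}$, for $g\in\Phi$. For $J\subseteq[m]$ put
\[
\Phi_J=\prod_{j\in J}\Phi_j,\qquad B_J(c)=R\cap\gamma_c(R\Phi_J).
\]
These subgroups increase with $J$, and $B_\emptyset(c)=\gamma_c(R)$.

\smallskip
\emph{Step 1: one truncation.} For every $J$ and $c$ there is an endomorphism
$\tau$ of $R$ such that, for $d$ large,
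\begin{equation}\label{T}\tag{T}
\tau(\xi)=\xi,\qquad\tau\equiv\mathrm{id}\pmod{B_J(c)},\qquad
\tau(B_J(d))\le\gamma_c(R).
\end{equation}

The construction imitates the Magnus expansion. Choose a free basis of
$\Phi_J$, and a set of representatives, including $1$, of the cosets
$\Phi_Jg$. Let $H$ be the free group on symbols $\eta(\omega,g)$, where $g$ is
a representative and $\omega$ is a sequence of fewer than $c$ basis elements.
Let a basis element $b$ act on $H$ by
\[
b\cdot\eta(\omega,g)=\eta(b\omega,g)\,\eta(\omega,g),
\]
where $\eta(b\omega,g)=1$ if $b\omega$ has length $c$. This map is triangular
with respect to length, so it is an automorphism. We obtain an action of the
free group $\Phi_J$ on $H$, and an equivariant homomorphism
\[
\varphi\colon R\to H,\qquad
\varphi(\xi_{hg})=h\cdot\eta(\emptyset,g)\quad(h\in\Phi_J).
\]
The $c$-th power of the augmentation ideal annihilates $H_{\ab}$. By
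\eqref{N1}, and by \eqref{N2} applied in $H\rtimes\Phi_J$, we get
$\varphi(B_J(d))\le\gamma_c(H)$ for $d>c^3$.

Define $\psi\colon H\to R$ on the generators, recursively, by
\[
\psi\eta(\emptyset,g)=\xi_g,\qquad
\psi\eta(b\omega,g)=b\,\psi\eta(\omega,g)\,b^{-1}\,\psi\eta(\omega,g)^{-1}.
\]
If $\eta=\eta(\omega,g)$ and $\omega$ has length less than $c-1$, then
$\psi(b\cdot\eta)=b\,\psi(\eta)\,b^{-1}$. If $\omega$ has length $c-1$, both
sides lie in $B_J(c)$. So $\psi$ is equivariant modulo $B_J(c)$. The composite
$\tau=\psi\varphi$ fixes $\xi_g$ for each representative $g$, and therefore it
satisfies \eqref{T}.

\smallskip
\emph{Step 2: a truncation which respects the other subgroups.} For every
$j\in[m]$ and every $c$ there is an endomorphism $\theta$ of $R$ such that,
for $d$ large,
\begin{align}
&\theta(\xi)=\xi,\qquad\theta\equiv\mathrm{id}\pmod{B_{\{j\}}(c)},
\label{T1}\tag{T1}\\
&\theta(B_{J\cup\{j\}}(d))\le B_J(c),\quad\text{for every }J\subseteq[m].
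\label{T2}\tag{T2}
\end{align}

We need \eqref{CR} inside $R$. For $e$ large in terms of $m$ and $c$, every
nonempty family $\mathcal U$ of subsets of $[m]$ and every $J$ satisfy
\begin{equation}\label{CRR}\tag{CR$'$}
\bigcap_{I\in\mathcal U}B_{I\cup J}(e)\le
\Bigl(\bigcap_{I\in\mathcal U}B_I(c)\Bigr)B_J(c).
\end{equation}
Indeed, \eqref{CR} in the free group $F(\{\xi\})*\Phi$ writes an element $u$
of the left side as $ab$, with $a\in\bigcap_I\gamma_c(R\Phi_I)$ and
$b\in\gamma_c(R\Phi_J)$. The retraction $\rho$ onto $\Phi$ preserves these
subgroups, and $\rho(a)\rho(b)=1$. So
$u=(a\rho(a)^{-1})(\rho(b)^{-1}b)$ is a decomposition as required.

Let $\mathcal U$ be an upward closed family of subsets of $[m]$ which contains
$\{j\}$. We show, by induction on the size of $\mathcal U$, that for every $c$
we can obtain \eqref{T1}, together with \eqref{T2} for the sets in
$\mathcal U$. For the smallest family, consisting of the sets which contain
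$j$, take the identity.

Suppose the statement known for $\mathcal U$, and let $J$ be maximal among the
sets not in $\mathcal U$. Given $c$, take $e\ge c$ as in \eqref{CRR}. Let
$\theta$ and $d_1\ge e$ be given by the statement for $\mathcal U$, with $e$ in
place of $c$. Let $\tau$ and $d\ge d_1$ be given by \eqref{T} for the set
$J\cup\{j\}$, with $d_1$ in place of $c$.

If $I\in\mathcal U$, then $I\cup J\in\mathcal U$ and $\tau\equiv\mathrm{id}$
modulo $B_{I\cup J\cup\{j\}}(d_1)$. Hence $\theta\tau\equiv\theta$ modulo
$B_{I\cup J}(e)$. By \eqref{CRR}, for each $g\in\Phi$ we can write
\[
\theta(\xi_g)^{-1}\,\theta\tau(\xi_g)=a_gb_g,\qquad
a_g\in\bigcap_{I\in\mathcal U}B_I(c),\quad b_g\in B_J(c),
\]
with $a_1=b_1=1$. Define an endomorphism $\theta'$ by
$\theta'(\xi_g)=\theta(\xi_g)a_g$. For $I\in\mathcal U$ we have
$\theta'\equiv\theta$ modulo $B_I(c)$. So $\theta'$ satisfies \eqref{T1}, and
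\eqref{T2} for the sets in $\mathcal U$. Moreover,
$\theta'\equiv\theta\tau$ modulo $B_J(c)$, and
\[
\theta\tau(B_{J\cup\{j\}}(d))\le\gamma_c(R)\le B_J(c).
\]
So \eqref{T2} holds also for $J$. After fewer than $2^m$ such steps,
$\mathcal U$ contains all subsets. The resulting $d$ depends only on $m$
and $c$.

\smallskip
\emph{Step 3: arbitrary sets of letters.} The group $R_Y$ is the free product
of copies of $R$, one for each letter of $Y$. Let $\theta$ be as in Step 2,
and let $\theta_Y$ act as $\theta$ on each copy. A substitution maps each copy
identically onto a copy, or kills it. So the endomorphisms $\theta_Y$ commute
with substitutions. They also fix $Y$. We claim that, for $d$ large and all
$i\in[m]$,
\begin{equation}\label{T3}\tag{T3}
\begin{gathered}
\theta_Y\equiv\mathrm{id}\pmod{B_j^Y(c)},\\
\theta_Y(B_j^Y(d))\le\gamma_c(R_Y),\qquad
\theta_Y(B_i^Y(d))\le B_i^Y(c).
\end{gathered}
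\end{equation}

The first statement follows from \eqref{T1}. Let $e$ be a value of $d$ for
which \eqref{T2} holds. Let $S_i$ be the normal closure in $R_Y$ of the copies
of $B_{\{i\}}(e)$; it is normalized by $\Phi$. By \eqref{T2}, for
$J=\emptyset$ and for $J=\{i\}$,
\[
\theta_Y(S_j)\le\gamma_c(R_Y),\qquad\theta_Y(S_i)\le B_i^Y(c).
\]
The $e$-th power of the augmentation ideal of $\Phi_i$ annihilates
$(R_Y/S_i)_{\ab}$, because it annihilates the image of each copy of $R$. By
\eqref{N1} and \eqref{N2}, $B_i^Y(d)\le S_i\gamma_c(R_Y)$ for $d>ec^2$. Since
$\theta_Y$ preserves $\gamma_c(R_Y)$, and this subgroup lies in $B_i^Y(c)$, we
get \eqref{T3}.

\smallskip
\emph{Step 4: inclusion and exclusion.} We now omit $Y$ from the notation,
except in $R_Y$. Put $c_1=c$. For $j=1,\dots,m$ in turn, choose $\theta_j$ and
$c_{j+1}\ge c_j$ so that \eqref{T3} holds for the index $j$, with $c_j$ and
$c_{j+1}$ in place of $c$ and $d$. Let $d\ge c_{m+1}$, and define
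\[
\partial_j(u)=\theta_j(u)^{-1}u,\qquad
\partial=\partial_1\circ\dots\circ\partial_m,\qquad
s(u)=u\,\partial(u)^{-1}.
\]
Here $\partial_m$ is applied first. These maps commute with substitutions, and
each $\partial_j$ sends $Y\cup\{1\}$ to $1$. This proves (1).

The values of $\partial_j$ lie in $B_j(c_j)$, and $\partial_i$ maps
$B_j(c_{i+1})$ into $B_j(c_i)$. Applying $\partial_{j-1},\dots,\partial_1$ in
this order, we see that the values of $\partial$ lie in $B_j(c)$. This
proves (2).

Finally, let $z\in\bigcap_jB_j(d)$, and compute modulo $\gamma_c(R_Y)$. Each
$\partial_j$ respects congruence modulo this fully invariant subgroup. Since
$\theta_j(z)\equiv1$, we have $\partial_j(uz)\equiv\partial_j(u)z$ for all $u$
and $j$. Hence $\partial(uz)\equiv\partial(u)z$, and
\[
s(uz)\equiv uz\,z^{-1}\partial(u)^{-1}=s(u).
\]
This proves (3).
\end{proof}

\end{document}
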